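\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\CI}{\mathbf{C}}
\newcommand{\ZI}{\mathbf{Z}}
\newcommand{\FI}{\mathbf{F}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\pause}{\par\bigskip\centerline{---}\bigskip}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{dfn}{Definition}

\title{\bf Hyperbolic Kazhdan groups\\ with the same von Neumann algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Connes' rigidity conjecture fails for Gromov hyperbolic groups, even up to quasi-isometry. For every $n$ we construct $n$ hyperbolic icc groups with Kazhdan's property T whose $\mathrm{II}_1$ factors and reduced $C^*$-algebras are isomorphic, and whose boundaries are pairwise non-homeomorphic. The counterexamples to the conjecture found earlier this year rely on an infinite abelian normal subgroup; here the amenable radical is trivial. The proof rests on a gluing theorem: the tracial algebra of a non-positively curved simple complex of groups depends only on the tracial algebras of its local groups and their inclusions. We also obtain counterexamples among groups acting on triangle complexes that satisfy \.Zuk's criterion $\lambda_1>1/2$.
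\end{abstract}

\tableofcontents

\section{Introduction}

The starting point of this article is Pichot's spectral study of property T \cite{Pichot}. Its subject is Connes' rigidity conjecture for the groups that owe property T to a local spectral criterion.

The results are stated first. Five numbered paragraphs then give their history and the ideas of the proofs, and an example closes the introduction.

\pause

Let $G$ be a countable group. The $*$-algebra $\CI[G]$ carries the trace $\tau$ that reads the coefficient of the identity. The pair $(\CI[G],\tau)$ determines the reduced $C^*$-algebra $C^*_r(G)$ and the von Neumann algebra $L(G)$. The latter is a $\mathrm{II}_1$ factor when $G$ is \emph{icc}, that is, infinite with all non-trivial conjugacy classes infinite. A $*$-isomorphism between group algebras will be called \emph{tracial} if it preserves $\tau$.

Connes conjectured that an icc group with property T is determined by its factor \cite{Connes82,Connes94}. Our main result is that the factor of a hyperbolic Kazhdan group need not even determine its Gromov boundary.

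\begin{thm}\label{main}
For every $n\geqslant 2$ there are hyperbolic icc groups $G_1,\dots,G_n$ with property T such that:
\begin{itemize}
\item[i.] the algebras $\CI[G_k]$ are tracially isomorphic, so that
\[
L(G_1)\cong\dots\cong L(G_n)\quad\text{and}\quad C^*_r(G_1)\cong\dots\cong C^*_r(G_n);
\]
\item[ii.] the torsion subgroup of the \v Cech cohomology group $\check H^2(\partial G_k;\ZI)$ has exponent exactly $2^k$.
\end{itemize}
In particular the boundaries $\partial G_k$ are pairwise non-homeomorphic, and no two of the groups are quasi-isometric or commensurable.
\end{thm}

The isomorphisms come from the following general statement. Its terms are recalled in \S\ref{notation}.

\begin{thm}\label{glue}
Let $G$ and $G'$ act on $\mathrm{CAT}(0)$ complexes $X$ and $X'$ with the same finite strict fundamental domain $K$. Suppose given, for each cell $\sigma$ of $K$, a tracial isomorphism $\theta_\sigma:\CI[G_\sigma]\to\CI[G'_\sigma]$, and suppose that these maps are compatible with the inclusions between stabilizers. Then they extend to a tracial isomorphism $\CI[G]\to\CI[G']$.
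\end{thm}

\pause

1. Property T survives when a group is replaced by a measured object. Connes and Jones showed that it can be read from the factor \cite{CJ}. Pichot characterized it, for measured equivalence relations, by a spectral gap for diffusion operators. He also proved that the local criterion of Garland, \.Zuk and Ballmann--\'Swi\k atkowski \cite{Garland,Zuk,BS} remains valid in that setting \cite{Pichot}. The rigidity problem goes in the opposite direction. It asks how much of the group, and of the polyhedron on which the criterion was checked, the measured object remembers.

\bigskip

2. Chifan, Ioana, Osin and Sun found the first Kazhdan groups that are determined by their factors \cite{CIOS}. The general conjecture was disproved in 2026 by OpenAI \cite{OpenAI} and by Zhou \cite{Zhou}. Their groups are semidirect products with an infinite abelian normal subgroup. The Fourier transform turns that subgroup into a probability space, and the factor forgets the group law of this space. In \cite{OpenAI} the two laws differ by a binary carry, as do those of $\ZI/4$ and $(\ZI/2)^2$. We borrow this idea.

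These constructions leave open the conjecture for groups with trivial amenable radical, and in particular for hyperbolic groups. To our knowledge Theorem \ref{main} gives the first counterexamples in either class.

\bigskip

3. In a hyperbolic icc group the Fourier transform can only be used locally. We apply it to finite abelian subgroups, which are not normal, and glue the resulting isomorphisms. That they glue to a $*$-isomorphism is formal. The content of Theorem \ref{glue} is that the trace is preserved. When $X$ is a tree this is a familiar property of amalgamated free products, and for graph products it is part of the theory of Caspers and Fima \cite{CF}. Those two constructions do not produce new Kazhdan groups, whereas two-dimensional complexes of groups do.

\bigskip

4. Property T requires the local groups to have large spectral gaps. Ours have the form $N\rtimes\FI_q$, where $N$ is the dual of an error-correcting code, and the gap is governed by the minimum distance of the code (compare \cite{ALW}). We therefore need a single good code that is a group for $n$ different laws. Witt vectors of polynomials of bounded degree provide one. The resulting groups are modelled on the Kac--Moody--Steinberg groups of Ershov and Jaikin-Zapirain \cite{EJ}, whose hyperbolic members were studied by Caprace, Conder, Kaluba and Witzel \cite{CCKW}.

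\bigskip

5. A difference between finite subgroups need not be visible at infinity. To make it so, we build from the code a finite $2$-complex whose fundamental group has exponent $2^k$, and we include the associated right-angled Coxeter group in one vertex group. This way of creating torsion in the cohomology of a boundary goes back to Bestvina--Mess and Dranishnikov \cite{BM,Dra}.

Torsion is essential to all of our examples. Nothing is proved here about torsion-free hyperbolic groups, or about lattices in Lie groups.

\pause

If one only wants non-isomorphic groups, a single triangle of finite groups is enough, and property T comes from the criterion in its original form. The following is proved in \S\ref{criterion}.

\begin{thm}\label{triangle}
Let $n\geqslant 2$ and $1/2\leqslant\lambda<1$. There are $n$ pairwise non-isomorphic hyperbolic icc Kazhdan groups with tracially isomorphic group algebras, each acting simply transitively on the faces of a $\mathrm{CAT}(-1)$ triangle complex whose links are finite, connected and satisfy $\lambda_1>\lambda$.
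\end{thm}

\section{Notation}\label{notation}

For a subset $S$ of a group, $\CI[S]$ is its linear span in the group algebra. For a finite subgroup $B$ we write $p_B=|B|^{-1}\sum_{b\in B}b$. This is the projection onto the $B$-invariant vectors in any unitary representation. For a finite set $C$, $\Fun(C)$ is the $*$-algebra of complex functions on $C$, with the uniform average as trace.

\medskip

A \emph{complex} is a piecewise Euclidean or piecewise hyperbolic polyhedral complex with finitely many shapes of cells. Groups act by cellular isometries. A \emph{string} is a finite sequence of points in which any two consecutive points lie in a common closed cell, and its length is the sum of the lengths of the corresponding segments. The distance between two points is the infimum of the lengths of the strings joining them, and this infimum is attained \cite[I.7]{BH}.

A subcomplex $K\subset X$ is a \emph{strict fundamental domain} for $G$ if it meets each orbit in exactly one point. The stabilizer $G_x$ of $x\in K$ is then the stabilizer $G_\sigma$ of the open cell containing $x$. The groups $G_\sigma$ and their inclusions form a \emph{simple complex of groups} over $K$. We use three standard facts.

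\begin{itemize}
\item[(F1)] If $X$ is simply connected, then $G$ is the direct limit of the $G_\sigma$. Conversely, if $K$ is simply connected and $G$ is that direct limit, then $X$ is simply connected \cite[II.12.20--21]{BH}.
\item[(F2)] Consider a simple complex of groups over a finite simply connected simplicial complex $K$ made of hyperbolic triangles. Suppose that, in the local development at each vertex, all embedded cycles of the link have length at least $2\pi$. Then the direct limit acts on a $\mathrm{CAT}(-1)$ complex with strict fundamental domain $K$ and with the given groups as stabilizers \cite[II.12.28, II.5.6]{BH}.
\item[(F3)] In a $\mathrm{CAT}(0)$ complex, local geodesics are geodesics. If the complex has no free faces, geodesics can be extended indefinitely \cite[II.1.4, II.5.10]{BH}.
\end{itemize}

\begin{dfn}
Let $(B_i)$ be a family of subgroups of a group. A \textnormal{relation of length $h\geqslant 2$} between them is an equality $b_1\cdots b_h=1$, where $b_j\in B_{i_j}\setminus\{1\}$ and $i_j\neq i_{j+1}$ for all $j$ modulo $h$.
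\end{dfn}

The integer $n\geqslant 2$ is fixed from now on, and $k$ ranges over $\{1,\dots,n\}$. We put $m=2^n+2$. The letter $q$ denotes a power of $2$ with $q\geqslant m$, to be chosen large later, and
\[
\varepsilon=\sqrt{2^n/q}.
\]

\section{A gluing theorem}

In this section we prove Theorem \ref{glue}, whose notation we keep.

The $\theta_\sigma$ give compatible homomorphisms from the groups $G_\sigma$ to the unitary group of $\CI[G']$. By (F1) they extend to a $*$-homomorphism $\theta:\CI[G]\to\CI[G']$. The same construction applied to the $\theta_\sigma^{-1}$ gives its inverse. It remains to prove that $\tau(\theta(g))=0$ for $g\neq 1$.

\medskip

Let $x,y\in K$ and $g\in G$, and let $w_0=x,w_1,\dots,w_h=gy$ be a string in $X$. Write $z_j\in K$ for the point in the orbit of $w_j$. For $1\leqslant j\leqslant h$ choose $f_j\in G$ such that the $j$-th segment lies in $f_jK$. Put
\[
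g_0=f_1,\qquad g_j=f_j^{-1}f_{j+1}\quad(0<j<h),\qquad g_h=f_h^{-1}g.
\]
Then $z_0=x,\dots,z_h=y$ is a string in $K$ with the same segment lengths, and
\begin{equation}\label{fold}
g=g_0g_1\cdots g_h,\qquad g_j\in G_{z_j}.
\end{equation}
Conversely, a string $(z_j)$ in $K$ and elements $g_j\in G_{z_j}$ \emph{unfold} to the string $w_j=g_0\cdots g_{j-1}z_j$, which joins $x$ to $g_0\cdots g_hy$.

For $\rho>0$ put
\[
\Omega(x,y,\rho)=\{g\in G:\ d(x,gy)<\rho\},
\]
and define $\Omega'(x,y,\rho)\subset G'$ in the same way.

\begin{lem}\label{balls}
The map $\theta$ sends $\CI[\Omega(x,y,\rho)]$ onto $\CI[\Omega'(x,y,\rho)]$.
\end{lem}

\begin{proof}
By the above, $\Omega(x,y,\rho)$ is the union of the sets $G_{z_0}\cdots G_{z_h}$ over all strings in $K$ from $x$ to $y$ of length less than $\rho$. Its span is therefore the sum of the spaces $\CI[G_{z_0}]\cdots\CI[G_{z_h}]$. The same description, with the same strings, holds in $G'$.
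\end{proof}

\begin{proof}[Proof of Theorem \ref{glue}]
Fix $x\in K$ and $g\neq1$. If $g\in G_x$, then $\tau(\theta(g))=0$ by hypothesis.

Otherwise, write the geodesic from $x$ to $gx$ as a string with segment lengths $\ell_1,\dots,\ell_h>0$, and decompose $g$ as in \eqref{fold}. We have $h\geqslant2$, since a closed cell meets each orbit at most once. Fix $0<j<h$. As the string is geodesic,
\[
d(z_{j-1},g_jz_{j+1})=\ell_j+\ell_{j+1}.
\]
So $g_j$ does not belong to $\Omega_j=\Omega(z_{j-1},z_{j+1},\ell_j+\ell_{j+1})$. For the scalar product defined by $\tau$, it is thus orthogonal to
\[
\CI[G_{z_j}\cap\Omega_j]=\CI[G_{z_j}]\cap\CI[\Omega_j].
\]
By Lemma \ref{balls}, $\theta$ maps this space onto $\CI[G'_{z_j}\cap\Omega'_j]$. By hypothesis, $\theta$ is an isometry from $\CI[G_{z_j}]$ onto $\CI[G'_{z_j}]$. Hence $\theta(g_j)$ is supported on $G'_{z_j}\setminus\Omega'_j$.

It follows that $\theta(g)$ is a linear combination of products $g'=g'_0\cdots g'_h$ with $g'_j\in G'_{z_j}$ and
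\[
d(z_{j-1},g'_jz_{j+1})\geqslant\ell_j+\ell_{j+1}\qquad(0<j<h).
\]
Unfold such a product in $X'$. The inequalities say that any two consecutive segments form a geodesic. We obtain a local geodesic of positive length from $x$ to $g'x$, and (F3) gives $g'\neq1$. Therefore $\tau(\theta(g))=0$.
\end{proof}

\section{One code and several group laws}\label{codes}

\subsection{Witt vectors}

Let $\mathcal R$ be a commutative $\FI_2$-algebra. The group of Witt vectors of length $k$ is the set $\mathcal R^k$ with a commutative group law whose neutral element is $(0,\dots,0)$. We need two of its properties \cite[II.6]{Serre}.
\begin{itemize}
\item Coordinate $j$ of a sum $x+y$ (for $0\leqslant j<k$) is a universal polynomial in the $x_i$ and $y_i$. It is homogeneous of weight $2^j$ when $x_i$ and $y_i$ have weight $2^i$.
\item One has $2\cdot(x_0,x_1,\dots)=(0,x_0^2,x_1^2,\dots)$.
\end{itemize}
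Let $+_k$ be the law on $\mathcal R^n$ given by Witt addition on the first $k$ coordinates and ordinary addition on the others. Every element has order dividing $2^k$. Consider the finite sets
\begin{align*}
\Sigma&=\FI_q^n,\\
C&=\{x\in\FI_q[s]^n:\ \deg x_j\leqslant2^{j+1}\text{ for }0\leqslant j<n\},\\
\tilde C&=\{x\in\FI_q[s,t]^n:\ \deg_sx_j\leqslant 2^{j+1}\text{ and }\deg_tx_j\leqslant2^{j+1}\text{ for }0\leqslant j<n\}.
\end{align*}
By homogeneity each of them is closed under every law $+_k$, and so is a group for that law. Evaluation at $s=a$ or $t=a$, for $a\in\FI_q$, gives maps $C\to\Sigma$ and $\tilde C\to C$. These are homomorphisms for all $k$ at once. Both families of maps have the following properties.
\begin{itemize}
\item[(C1)] The values at three distinct points can be prescribed arbitrarily.
\item[(C2)] A non-zero element vanishes at no more than $2^n$ points.
\end{itemize}
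Indeed all the degree bounds lie between $2$ and $2^n$.

Let $A_k$, $E_k$ and $N_k$ be the character groups of $(\Sigma,+_k)$, $(C,+_k)$ and $(\tilde C,+_k)$. They have exponent $2^k$. Regarding characters as functions gives trace-preserving identifications
\begin{equation}\label{fourier}
\CI[E_k]=\Fun(C),\qquad\CI[N_k]=\Fun(\tilde C).
\end{equation}
The right-hand sides do not depend on $k$.

\subsection{The vertex groups}

The additive group $B=\FI_q$ acts on $\tilde C$ by translating the variable $t$, and this action respects every law $+_k$. Put
\[
V_k=N_k\rtimes B.
\]
We regard $E_k$ as a subgroup of $N_k$ through evaluation at $t=0$. Its conjugates under $B$ correspond to the other evaluations. They generate $N_k$ by (C2), so $V_k=\langle E_k,B\rangle$. Moreover
\begin{equation}\label{crossed}
\CI[V_k]=\Fun(\tilde C)\rtimes B.
\end{equation}
This algebra, its trace, and the embeddings of $\Fun(C)$ and $B$ in it do not depend on $k$.

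We also need a vertex group that involves no Witt vectors. Let $N$ be the character group of the additive group of polynomials of degree at most $2$ in $\FI_q[t]$, and put $U=N\rtimes B$. Let $B'\subset N$ consist of the characters that factor through evaluation at $0$. Then $U=\langle B',B\rangle$, and we fix an isomorphism $B'\cong\FI_q$. Finally let $\zeta\in N$ be a non-trivial character that depends only on the coefficient of $t^2$. It has order $2$.

\begin{lem}\label{local}\leavevmode
\begin{itemize}
\item[i.] Every relation between $E_k$ and $B$ in $V_k$, or between $B'$ and $B$ in $U$, has length at least $8$.
\item[ii.] The element $\zeta$ is not a product of fewer than five elements of $B'\cup B$.
\item[iii.] One has $\norm{p_{E_k}p_B-p_{V_k}}\leqslant\varepsilon$ and $\norm{p_{B'}p_B-p_U}\leqslant\varepsilon$ in operator norm.
\end{itemize}
\end{lem}

\begin{proof}
We prove \emph{i} and \emph{iii} for $V_k$. The proofs use only (C1) and (C2), which also hold for polynomials of degree at most $2$.

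\emph{i.} Suppose $e_1b_1\cdots e_hb_h=1$ with $h\leqslant3$ and all letters non-trivial. Then $b_1+\dots+b_h=0$, so $h\geqslant 2$. The partial sums $b_1+\dots+b_{j-1}$, for $1\leqslant j\leqslant h$, are distinct, because cyclically consecutive ones are. The relation thus says that a product of non-trivial characters, factoring through $h$ distinct evaluations, is trivial. This contradicts (C1).

\emph{ii.} An alternating word of length at most $4$ has at most two letters in $B'$. If it represented $\zeta$, then $\zeta$ would factor through the evaluations at two points. But a polynomial of degree at most $2$ vanishing at two given points can have any coefficient of $t^2$.

\emph{iii.} In $\Fun(\tilde C)$, the projection $p=p_{E_k}-p_{N_k}$ is the indicator function of the non-zero elements that vanish at $t=0$. We have $p_{E_k}p_B-p_{V_k}=pp_B$ and $p_Bpp_B=fp_B$, where $f$ is the average of the translates of $p$. By (C2), $0\leqslant f\leqslant2^n/q$. Hence $\norm{pp_B}^2\leqslant\varepsilon^2$.
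\end{proof}

\section{Coxeter groups that detect the law}\label{coxeter}

\subsection{A finite complex}

Choose distinct points $a_1,\dots,a_m\in\FI_q$. By (C2), evaluation at these points embeds $C$ in $\Sigma^m$. Dually there is an exact sequence
\[
1\to R_k\to A_k^m\to E_k\to1 .
\]

\begin{lem}\label{dual}
The group $R_k$ has exponent $2^k$. Each of its non-trivial elements has at least four non-trivial coordinates.
\end{lem}

\begin{proof}
The second assertion is dual to (C1). For the first, note that $R_k$ is the character group of $(\Sigma^m,+_k)/C$. Let $x\in\Sigma^m$ be equal to $(1,0,\dots,0)$ at $a_1$ and to $0$ at the other points. Then $2^{k-1}x$ is non-zero and vanishes at $m-1>2^n$ points. By (C2) it is not in $C$.
\end{proof}

Let $Z$ be the cone on the finite set $A_k$, that is, the star whose leaves are the elements of $A_k$. The group $A_k$ acts on it by translation. We identify the edge from the identity leaf to the apex with $[0,1]$. Put
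\[
Y=\{y\in Z^m:\ \text{at most two coordinates of $y$ are not leaves}\},\qquad Q=Y\cap[0,1]^m .
\]
Thus $Q$ is the union of the two-dimensional faces of the cube that contain the origin. It is a strict fundamental domain for $A_k^m$ on $Y$. The stabilizer of $y\in Q$ is $A_k^{I}$, where $I=\{i:y_i=1\}$ has at most two elements.

The direct limit of these stabilizers is $A_k^m$ and $Q$ is contractible, so $Y$ is simply connected by (F1). By Lemma \ref{dual}, $R_k$ acts freely on $Y$. Hence the finite $2$-complex
\[
\Lambda_k=Y/R_k
\]
has fundamental group $R_k$.

The group $E_k$ acts on $\Lambda_k$ with strict fundamental domain $Q$. The stabilizers are the images $E_{k,I}$ of the groups $A_k^I$. Under \eqref{fourier},
\begin{equation}\label{sub}
\CI[E_{k,I}]=\{f\in\Fun(C):\ f(x)\text{ depends only on }(x(a_i))_{i\in I}\},
\end{equation}
which does not depend on $k$.

\begin{lem}\label{puncture}
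For every point $x\in\Lambda_k$ one has $H_1(\Lambda_k\setminus\{x\};\ZI)\cong R_k$.
\end{lem}

\begin{proof}
Lift $x$ to $y\in Y$, and let $\mathcal L$ be the common link of $x$ and $y$. There are three cases.
\begin{itemize}
\item If all coordinates of $y$ are leaves, $\mathcal L$ is the complete graph on the $m$ indices.
\item If only $y_i$ is not a leaf, $\mathcal L$ is the complete bipartite graph between the directions at $y_i$ in $Z$ and the other $m-1$ indices.
\item If $y_i$ and $y_j$ are not leaves, $\mathcal L$ is the complete bipartite graph between the directions at $y_i$ and those at $y_j$.
\end{itemize}
So $\mathcal L$ is connected. Its first homology is generated by triangles in the first case and by squares in the other two.

Take three indices, including all those at which $y$ is not a leaf. For each of them take an arc of $Z$ that joins two leaves and contains the corresponding coordinate of $y$. Keep the remaining coordinates fixed. The boundary of the product of the three arcs is a $2$-sphere in $Y$ through $y$. Each of the triangles and squares above is the link of $y$ in such a sphere.

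An element of $R_k$ that relates two points of this sphere is trivial outside the three indices. By Lemma \ref{dual} the sphere therefore embeds in $\Lambda_k$. So the first map in the exact sequence
\[
H_2(\Lambda_k)\to H_1(\mathcal L)\to H_1(\Lambda_k\setminus\{x\})\to H_1(\Lambda_k)\to\tilde H_0(\mathcal L)=0
\]
of the pair $(\Lambda_k,\Lambda_k\setminus\{x\})$ is onto. The lemma follows, since $H_1(\Lambda_k)=R_k$.
\end{proof}

\subsection{Triangulation}

Cut each square of $Q$ along its diagonal through the origin, and extend equivariantly. This makes $\Lambda_k$ a simplicial complex, with the cosets of the groups $E_{k,I}$ as vertices.

We then apply Dranishnikov's subdivision \cite{Dra} (see also \cite{PS}). Each edge $vw$ receives its midpoint $\mu_{vw}$. Each triangle $uvw$ receives a smaller concentric homothetic triangle $c_uc_vc_w$, and $c_v$ is joined to $v$, $\mu_{uv}$ and $\mu_{vw}$, and likewise for $c_u$ and $c_w$.

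The result is a flag complex in which every $4$-cycle has a diagonal. Indeed, the neighbours of $c_v$ form a pentagon without diagonals. A common neighbour of two non-consecutive vertices of this pentagon is either $c_v$ or a vertex of the pentagon. Finally, a cycle that avoids all the vertices $c_v$ has length at least $6$.

From now on $\Lambda_k$ and $Q$ carry this triangulation. \emph{The simplicial complex $Q$ depends only on $n$.}

\begin{lem}\label{simplex}
If $\sigma$ is a closed simplex of $\Lambda_k$, or is empty, then the torsion subgroup of $H^2(\Lambda_k\setminus\sigma;\ZI)$ is isomorphic to $R_k$.
\end{lem}

\begin{proof}
By the universal coefficient theorem it suffices to show that $H_1(\Lambda_k\setminus\sigma)\cong R_k$. This is known when $\sigma$ is empty.

Otherwise, consider the triangulation before Dranishnikov's subdivision, and choose a vertex $x$ of $\sigma$ that lies in the lowest possible skeleton of it. Let $O$ be the union of its open simplices whose closure contains $x$. Then $\sigma\subset O$, and $\sigma$ is star-shaped about $x$. Radial projection from $x$ is a deformation retraction of both $\Lambda_k\setminus\sigma$ and $\Lambda_k\setminus\{x\}$ onto $\Lambda_k\setminus O$. Now apply Lemma \ref{puncture}.
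\end{proof}

\subsection{The groups $P_k$}

Let $W_k$ be the right-angled Coxeter group with nerve $\Lambda_k$, and put
\[
P_k=W_k\rtimes E_k .
\]
Write the number of vertices of $Q$ as $r-2$, and let $s_1,\dots,s_{r-2}$ be the corresponding Coxeter generators. Together with $E_k$ they generate $P_k$. The integer $r$ depends only on $n$.

\begin{prop}\label{P}\leavevmode
\begin{itemize}
\item[i.] The group $P_k$ is hyperbolic.
\item[ii.] The torsion subgroup of $H^3(P_k;\ZI P_k)$ has exponent $2^k$.
\item[iii.] There is a tracial isomorphism $\CI[P_k]\to\CI[P_1]$ that sends each $s_j$ to $s_j$ and extends the identification $\CI[E_k]=\CI[E_1]$ given by \eqref{fourier}.
\end{itemize}
\end{prop}

\begin{proof}
\emph{i.} The nerve is flag and every $4$-cycle has a diagonal, so $W_k$ is hyperbolic \cite[\S12.6]{Davis}. It has finite index in $P_k$.

\emph{ii.} By Shapiro's lemma, $H^3(P_k;\ZI P_k)\cong H^3(W_k;\ZI W_k)$. Davis' formula \cite[\S8.5]{Davis} expresses the latter as
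\[
\bigoplus_{w\in W_k}H^2(\Lambda_k\setminus\sigma_w;\ZI),
\]
where $\sigma_w$ is the simplex, possibly empty, spanned by the letters with which a reduced word for $w$ can end. Lemmas \ref{simplex} and \ref{dual} give the result.

\emph{iii.} The group $P_k$ acts on the Davis complex of $W_k$, which is a $\mathrm{CAT}(0)$ cube complex \cite[\S12.2]{Davis}. The fundamental chamber of $W_k$ has one cube for each pair $\sigma\subset\sigma'$ of possibly empty simplices of $\Lambda_k$. The cubes with $\sigma'\subset Q$ form a strict fundamental domain for $P_k$, which does not depend on $k$.

The stabilizer of such a cube is $W_\sigma\times E_{k,\sigma'}$. Here $W_\sigma$ is the elementary abelian group generated by the vertices of $\sigma$, and $E_{k,\sigma'}$ is the pointwise stabilizer of $\sigma'$ in $E_k$. The latter is $E_k$ if $\sigma'$ is empty, and otherwise is $E_{k,I}$ for a set $I$ depending only on $\sigma'$. By \eqref{fourier} and \eqref{sub}, the tracial algebras of these stabilizers and their inclusions do not depend on $k$. Theorem \ref{glue} applies.
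\end{proof}

The relations between the generators of $P_k$ are too short for the next section. To lengthen them we add two free involutions:
\[
\tilde P_k=P_k*\langle u\rangle*\langle u'\rangle,\qquad u^2=u'^2=1 .
\]
This is a hyperbolic group. It is generated by $E_k$ and the $r$ involutions
\[
\zeta_j=(uu')^{100j}\,s_j\,(uu')^{-100j}\quad(1\leqslant j\leqslant r-2),\qquad\zeta_{r-1}=u,\qquad\zeta_r=u'.
\]

\begin{lem}\label{long}
Every relation between $E_k,\langle\zeta_1\rangle,\dots,\langle\zeta_r\rangle$ has length at least $100$. There is a tracial isomorphism $\CI[\tilde P_k]\to\CI[\tilde P_1]$ that sends each $\zeta_j$ to $\zeta_j$ and extends $\CI[E_k]=\CI[E_1]$.
\end{lem}

\begin{proof}
Consider a shorter relation. It must involve a letter other than $u$ and $u'$. Give the letters of $E_k$ the index $0$, and substitute the definition of $\zeta_j$ for $j\leqslant r-2$. We get a cyclic word in which non-trivial elements of $P_k$ alternate with elements
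\[
(uu')^{-100i}\,w\,(uu')^{100j}.
\]
Here $w$ is a reduced word in $u,u'$ of length less than $100$, and it is non-empty if $i=j$. All these elements are non-trivial, which contradicts the normal form theorem for free products.

The second assertion follows from Proposition \ref{P}.\emph{iii} and from Theorem \ref{glue} applied to the Bass--Serre tree.
\end{proof}

\section{The hyperbolic Kazhdan groups}\label{groups}

Since $r$ depends only on $n$, we may now choose $q$ so large that $2r\varepsilon<1$.

\subsection{Construction}

Let $\Theta$ be the following bipartite graph. Its vertices of the first kind are $x_0,\dots,x_{2r}$ and $y_1,\dots,y_r$. Its vertices of the second kind are $v_\infty$ and the $v_{ij}$ for $0\leqslant i<j\leqslant2r$. The edges join
\[
v_{ij}\text{ to }x_i\text{ and }x_j,\qquad v_{2j-1,2j}\text{ to }y_j,\qquad v_\infty\text{ to }x_0\text{ and to every }y_j .
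\]
Let $K$ be the cone on $\Theta$, with apex $o$. We define a simple complex of groups over $K$.
\begin{itemize}
\item The cells that contain $o$ carry the trivial group.
\item The vertex $x_0$ carries $B_0=E_k$. For $i\geqslant1$, the vertex $x_i$ carries a copy $B_i$ of $\FI_q$. Each $y_j$ carries $\ZI/2$.
\item An edge of $\Theta$ carries the group of its endpoint of the first kind.
\item The vertex $v_{0j}$ carries a copy of $V_k$, into which $B_0$ and $B_j$ embed as $E_k$ and $B$.
\item For $i\geqslant1$, the vertex $v_{ij}$ carries a copy of $U$, into which $B_i$ and $B_j$ embed as $B'$ and $B$. At $v_{2j-1,2j}$, the group of $y_j$ embeds as $\langle\zeta\rangle$.
\item The vertex $v_\infty$ carries $\tilde P_k$, into which $B_0$ embeds as $E_k$ and the group of $y_j$ as $\langle\zeta_j\rangle$.
\end{itemize}

\begin{dfn}
The group $G_k$ is the direct limit of this complex of groups.
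\end{dfn}

In $G_k$ we have $\zeta_j\in\langle B_{2j-1},B_{2j}\rangle$. Hence \emph{$G_k$ is generated by the finite groups $B_0,\dots,B_{2r}$.}

\subsection{Curvature}

\begin{prop}\label{cat}
There is a piecewise hyperbolic metric on $K$, independent of $k$, such that $G_k$ acts on a $\mathrm{CAT}(-1)$ complex $X_k$ with strict fundamental domain $K$ and with the groups above as stabilizers. The complex $X_k$ has no free faces.
\end{prop}

\begin{proof}
First make each triangle Euclidean, with a right angle at its vertex of the first kind, and with
\[
|ox_i|=\sin\frac\pi7,\qquad|oy_j|=\sin\frac{3\pi}7,\qquad|ov_{ij}|=1,\qquad|ov_\infty|=10 .
\]
The other angles, according to the edge of $\Theta$ opposite to $o$, are as follows.
\[
\begin{array}{c|c|c}
\text{edge of }\Theta&\text{angle at the vertex }v&\text{angle at }o\\ \hline
x_iv_{ij}\text{ or }x_jv_{ij}&\pi/7&5\pi/14\\
y_jv_{2j-1,2j}&3\pi/7&\pi/14\\
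x_0v_\infty\text{ or }y_jv_\infty&\text{between }1/25\text{ and }1/10&>\pi/2-1/10
\end{array}
\]
We now bound from below the embedded cycles in the links of the local developments.

\emph{At a vertex of the first kind}, the link is a complete bipartite graph with edges of length $\pi/2$. Its cycles have length at least $2\pi$.

\emph{At $o$}, the link is $\Theta$. A cycle that avoids $v_\infty$ also avoids the $y_j$. It has at least six edges, hence length at least $15\pi/7$. A cycle through $v_\infty$ contains two edges at $v_\infty$ and some edge $y_jv_{2j-1,2j}$. It continues from $v_{2j-1,2j}$ to $x_0$ or to another vertex $v_{2l-1,2l}$, along at least three edges of length $5\pi/14$. Its length exceeds
\[
\pi-\frac15+\frac\pi{14}+\frac{15\pi}{14}>2\pi .
\]

\emph{At a vertex of the second kind}, with group $V$, the link joins each $g\in V$ to its cosets modulo the adjacent edge groups. An embedded cycle gives a relation between these edge groups, and each letter contributes twice the corresponding angle.

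At $v_\infty$, Lemma \ref{long} gives a length of at least $200/25>2\pi$. At $v_{ij}$, Lemma \ref{local} leaves three possibilities:
\begin{itemize}
\item no letter $\zeta$ and at least eight other letters;
\item one letter $\zeta$ and at least five others;
\item at least two letters $\zeta$, separated by at least two others.
\end{itemize}
In each case the length is at least $16\pi/7$.

All the bounds are strictly larger than $2\pi$, except at the vertices of the first kind. Multiply the lengths of the edges at $o$ by a small number, and replace each triangle by the hyperbolic right triangle with these two side lengths. The right angles are unchanged and the other angles change arbitrarily little. So (F2) applies.

Finally, every vertex of $\Theta$ has degree at least $2$, and every edge of $\Theta$ carries a non-trivial group. Thus every edge of $X_k$ lies in at least two triangles.
\end{proof}

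\begin{prop}\label{hyp}
The group $G_k$ is hyperbolic.
\end{prop}

\begin{proof}
We use Martin's combination theorem \cite{Martin}. It states that the fundamental group of a finite non-positively curved simple complex of groups is hyperbolic under the following conditions: the universal cover is hyperbolic; the local groups are hyperbolic and their inclusions are quasiconvex; and the subsets of the universal cover that are fixed pointwise by an infinite subgroup have uniformly bounded diameter.

Here $X_k$ is $\mathrm{CAT}(-1)$, and all the local groups are finite except the hyperbolic vertex group $\tilde P_k$. A subgroup that fixes two distinct points fixes the geodesic between them. It then fixes a point that is not a vertex, so it is finite.
\end{proof}

\subsection{The spectral gap}

The following criterion is due to Dymara--Januszkiewicz \cite{DJ} and, with this constant, to Ershov--Jaikin-Zapirain \cite{EJ}. As in \cite[\S8]{Pichot}, the proof adds up local inequalities to get a global one.

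\begin{lem}\label{gap}
Let $G$ be generated by finite subgroups $B_0,\dots,B_h$. Suppose that each $B_{ij}=\langle B_i,B_j\rangle$, $i<j$, is finite and that $\norm{p_{B_i}p_{B_j}-p_{B_{ij}}}\leqslant\varepsilon$. If $h\varepsilon<1$, then $G$ has property T.
\end{lem}

\begin{proof}
Work in a unitary representation of $G$, and put
\[
\Delta=\sum_i(1-p_{B_i}),\qquad\Delta_{ij}=2-p_{B_i}-p_{B_j}.
\]
Two orthogonal projections satisfy $\norm{p+p'}\leqslant1+\norm{pp'}$. Apply this on the orthogonal complement of the $B_{ij}$-invariant vectors. It shows that the spectrum of $\Delta_{ij}$ lies in $\{0\}\cup[1-\varepsilon,2]$. Therefore
\[
\Delta^2-\Delta=\sum_{i<j}(\Delta_{ij}^2-\Delta_{ij})\geqslant-\varepsilon\sum_{i<j}\Delta_{ij}=-h\varepsilon\Delta .
\]
So the spectrum of $\Delta$ avoids the interval $(0,1-h\varepsilon)$. If the representation has almost invariant vectors, then $0$ is in this spectrum and is isolated. Hence $\Delta$ has a non-zero kernel, and this kernel consists of invariant vectors.
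\end{proof}

\begin{lem}\label{icc}
Let a hyperbolic Kazhdan group $G$ act with a finite strict fundamental domain on a two-dimensional $\mathrm{CAT}(0)$ complex $X$ without free faces. If some point has trivial stabilizer, then $G$ is icc.
\end{lem}

\begin{proof}
By (F3), $X$ is unbounded, so $G$ is infinite. Having property T, it is non-elementary. The elements with finite conjugacy class then form a finite normal subgroup $F$.

The fixed set of $F$ is non-empty, closed, convex and $G$-invariant. The distance to this set is a convex function, and it is bounded by cocompactness. It therefore vanishes on every geodesic ray that starts in the fixed set. By (F3) these rays cover $X$. So $F$ acts trivially, and $F=\{1\}$.
\end{proof}

\subsection{The boundary}

\begin{lem}\label{spectral}
Let $G$ act on a contractible complex of dimension at most $2$, with a finite strict fundamental domain. Suppose that all cells of this domain have finite stabilizers, except one vertex with stabilizer $P$. Then $H^3(G;M)\cong H^3(P;M)$ for every free $\ZI G$-module $M$.
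\end{lem}

\begin{proof}
There is a spectral sequence
\[
E_1^{i,j}=\bigoplus_{\dim\sigma=i}H^j(G_\sigma;M)\ \Longrightarrow\ H^{i+j}(G;M),
\]
where $\sigma$ runs over the cells of the fundamental domain \cite[VII.7]{Brown}. A finite group has no cohomology in positive degree with coefficients in a free module. So all terms with $i\geqslant1$ and $i+j\geqslant3$ vanish. In total degree $3$ only $E_1^{0,3}=H^3(P;M)$ remains, and all differentials leaving it are zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $G_k$ is hyperbolic by Proposition \ref{hyp}. It is generated by $B_0,\dots,B_{2r}$, and each pair of these generates a copy of $V_k$ or $U$. Since $2r\varepsilon<1$, Lemmas \ref{local}.\emph{iii} and \ref{gap} give property T. Proposition \ref{cat} and Lemma \ref{icc} show that $G_k$ is icc.

\emph{i.} The groups $G_k$ and $G_1$ act on $\mathrm{CAT}(-1)$ complexes with the same strict fundamental domain $K$. For the local groups $E_k$, $V_k$ and $\tilde P_k$, take the tracial isomorphisms given by \eqref{fourier}, \eqref{crossed} and Lemma \ref{long}. For all the other local groups, take the identity. These maps agree on $\CI[E_k]$, and they fix the groups $B_i$ for $i\geqslant1$ and the involutions $\zeta_j$. So they are compatible, and Theorem \ref{glue} gives a tracial isomorphism $\CI[G_k]\to\CI[G_1]$.

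This map extends to a unitary $\ell^2(G_k)\to\ell^2(G_1)$ that intertwines the left regular representations of the two algebras. It therefore induces isomorphisms of their norm closures and of their weak closures.

\emph{ii.} By Bestvina and Mess \cite[Corollary 1.3]{BM}, one has $\check H^2(\partial G;\ZI)\cong H^3(G;\ZI G)$ for a hyperbolic group $G$. Apply Lemma \ref{spectral} to $G_k$ acting on $X_k$, and then to $\tilde P_k$ acting on its Bass--Serre tree. This gives
\[
\check H^2(\partial G_k;\ZI)\cong H^3(G_k;\ZI G_k)\cong H^3(\tilde P_k;\ZI G_k)\cong H^3(P_k;\ZI G_k).
\]
The hyperbolic group $P_k$ is of type $\mathrm{FP}_\infty$, so its cohomology commutes with direct sums. The last group is thus a non-empty direct sum of copies of $H^3(P_k;\ZI P_k)$. By Proposition \ref{P}.\emph{ii}, its torsion subgroup has exponent $2^k$.

The final assertion holds because a quasi-isometry between hyperbolic groups induces a homeomorphism between their boundaries.
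\end{proof}

\section{Triangle complexes with $\lambda_1>1/2$}\label{criterion}

We end with Theorem \ref{triangle}, which does not use the Coxeter groups of \S\ref{coxeter}. As usual, $\lambda_1$ is the smallest non-zero eigenvalue of the Laplacian of the simple random walk on a finite connected graph.

\begin{proof}[Proof of Theorem \ref{triangle}]
Choose $q$ so that $\varepsilon<1-\lambda$. Let $K$ be the hyperbolic triangle with three angles $\pi/4$. Give its face the trivial group, and its edges the groups $B_0=E_k$ and $B_1\cong B_2\cong\FI_q$. At the vertices put
\[
\langle B_0,B_1\rangle\cong V_k,\qquad\langle B_0,B_2\rangle\cong V_k,\qquad\langle B_1,B_2\rangle\cong U,
\]
with the embeddings of \S\ref{groups}. Let $\Gamma_k$ be the direct limit.

The link at a vertex with group $V=\langle B_i,B_j\rangle$ is the connected bipartite graph with vertex set $V/B_i\sqcup V/B_j$ and edge set $V$. Its girth is at least $8$ by Lemma \ref{local}.\emph{i}. By (F2), $\Gamma_k$ acts simply transitively on the faces of a locally finite $\mathrm{CAT}(-1)$ complex, which has no free faces. In particular $\Gamma_k$ is hyperbolic.

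Identify the functions on the two sides of the link with the right $B_i$-invariant and right $B_j$-invariant vectors of $\ell^2(V)$. The random walk operator passes from one side to the other by the projections $p_{B_j}$ and $p_{B_i}$. Hence, by Lemma \ref{local}.\emph{iii},
\[
\lambda_1\geqslant1-\norm{p_{B_i}p_{B_j}-p_V}\geqslant1-\varepsilon>\lambda\geqslant\tfrac12 .
\]
Property T follows from the criterion $\lambda_1>1/2$, or from Lemma \ref{gap} with $h=2$. Lemma \ref{icc} shows that $\Gamma_k$ is icc. Theorem \ref{glue}, with \eqref{fourier} and \eqref{crossed}, shows that the algebras $\CI[\Gamma_k]$ are tracially isomorphic.

It remains to distinguish the groups. An element of finite order fixes a vertex, so it is conjugate into a copy of $U$ or $V_k$. In $U$ all orders divide $4$. In $V_k$ all squares lie in $N_k$, so all orders divide $2^{k+1}$. Now take $e\in E_k$ of order $2^k$ and a non-trivial $b\in B$. By (C1), the element $(eb)^2=e\cdot beb^{-1}$ has order $2^k$. So the largest order of a torsion element of $\Gamma_k$ is exactly $2^{k+1}$, and the groups $\Gamma_1,\dots,\Gamma_n$ are pairwise non-isomorphic.
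\end{proof}

\end{document}
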